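\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}

\title{Spectral Sets with Prescribed Cyclotomic Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite set of integers satisfying the Coven--Meyerowitz conditions (T1) and (T2) is spectral. We show that neither condition is necessary, and that spectrality imposes no relation at all among finitely many given cyclotomic divisors. For every $M$ and every integer-valued function $f$ on $\ZZ_M$ there is a spectral set whose distribution modulo $M$ is a constant plus a positive multiple of $f$. For every prime $p$ there is a spectral set whose cardinality is divisible by $p$, although its mask polynomial has no cyclotomic divisor of $p$-power order. In particular, the ``spectral $\Rightarrow$ tile'' direction of Fuglede's conjecture fails in cyclic groups and on the real line.
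\end{abstract}

\section{Introduction}

\subsection{Tilings of the integers and the Coven--Meyerowitz conditions}

For a finite set $A$ of nonnegative integers let $A(X)=\sum_{a\in A}X^a$ be its mask polynomial. Write $\Phi_d$ for the $d$-th cyclotomic polynomial, and $S_A$ for the set of prime powers $s$ with $\Phi_s\mid A(X)$. Coven and Meyerowitz \cite{CM} introduced two conditions:

\smallskip
(T1) $|A|=\prod_{s\in S_A}\Phi_s(1)$;

\smallskip
(T2) $\Phi_{s_1\cdots s_l}\mid A(X)$ whenever $s_1,\dots,s_l\in S_A$ are powers of distinct primes.
\smallskip

\noindent They proved that the two conditions together imply that $A$ tiles $\ZZ$ by translations, and that every tile satisfies (T1). Proofs that every tile also satisfies (T2) have recently been announced; see \cite{Pr} and the account in \cite{SW}. We do not use them.

\subsection{Spectral sets and pd-tiling}

A set $A\subset\ZZ_N$ is \emph{spectral} if some set of characters of $\ZZ_N$ restricts to an orthogonal basis of $\ell^2(A)$. Any set of integer representatives of $A$ then also has an orthogonal basis of exponentials, and is called spectral too. Fuglede \cite{Fu} conjectured that spectral sets and translational tiles in $\RR^d$ coincide. Tao \cite{Tao} disproved this for $d\ge5$, and the dimension has since been lowered to $2$ \cite{Zh}.

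In dimension one, {\L}aba \cite{La} showed that (T1) and (T2) imply spectrality. Conversely, spectral subsets of $\ZZ_N$ are tiles satisfying both conditions when $N$ has at most two prime factors (Song and Wang \cite{SW}, Fan and Kiss \cite{FK}), and when $N$ is square-free (Tan and Zhang \cite{TZ}). These papers leave the general case open.

\begin{problem}\label{prob1}
Does every spectral set of integers satisfy (T1)? Does it satisfy (T2), or any other relation among cyclotomic divisors?
\end{problem}

Every spectral set $A$ \emph{pd-tiles} its group: $\mathbf 1_A*g=1$ for some nonnegative positive definite $g$ with $g(0)=1$ \cite{KMMS}. The closest earlier results concern this relaxation. Kiss, Londner, Matolcsi and Somlai \cite{KLMS} found pd-tilings of $\ZZ_{p^4q^2}$ by two \emph{functions} that violate (T2), and asked whether such functions can lead to examples made of sets. Weak complements of tiles that violate (T2) appear in \cite{KMaMS}. Fan and Kiss \cite{FK} constructed a set that pd-tiles $\ZZ_{324000}$ and violates (T1), and showed that it is not spectral.

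\subsection{Spectral sets with prescribed cyclotomic divisors}

We answer all parts of Problem \ref{prob1} in the negative.

\begin{theorem}\label{main}
Let $M\ge2$ and let $f:\ZZ_M\to\ZZ$ be arbitrary. There are an integer $n$ coprime to $M$, a spectral set $A\subset\ZZ_{M^3n^2}$ with $|A|=Mn$, and positive integers $c_0,c_1$ such that
\begin{equation}\label{shadow}
|\{a\in A: a\equiv x \bmod M\}|=c_0+c_1f(x)\qquad(x\in\ZZ_M).
\end{equation}
One can take $n$ square-free. Alternatively, there is a number $k_0(M)$ such that the prime factors of $n$ can be confined to any given set of $k_0(M)$ primes not dividing $M$.
\end{theorem}

For instance, the functions of \cite{KLMS} become reductions of spectral sets after scaling and adding a constant.

\begin{corollary}\label{patterns}
Let $D$ be any set of divisors $d>1$ of $M$. There is a spectral set $A$ of integers such that, for $d\mid M$, we have $\Phi_d\mid A(X)$ if and only if $d\in D$.
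\end{corollary}

The choice $M=6$, $D=\{2,3\}$ violates (T2). Condition (T1) fails as well.

\begin{corollary}\label{T1}
For every prime $p$ there is a spectral set $A$ of integers, of square-free cardinality divisible by $p$, such that $\Phi_{p^\alpha}\nmid A(X)$ for all $\alpha\ge1$. The set $A+[0,1)$ is spectral and does not tile $\RR$.
\end{corollary}

The examples are extremely large. They do not decide whether spectral sets tile $\ZZ_N$ when $N$ has three prime factors, nor whether the cardinality of a spectral subset of $\ZZ_N$ must divide $N$.

\medskip

The character matrix of a standard spectral pair factors into small Fourier matrices, one for each member of $S_A$, and each acting on one digit. In our construction the digits that are used vary from one part of the matrix to another. This needs a set of words that can be told apart in many different ways.

The separation condition for words is Keller's condition for cube tilings, which also describes the spectra of a cube \cite{LRW}. Our local modifications are column shifts of the kind used by Szab\'o \cite{Sz}. As in \cite{Sz} and in the processes of Baumeler and Wolf \cite{BW}, the digits are not read in any one order. The final assembly is related to the block constructions of Craigen \cite{Cr} and Di\c{t}\u{a} \cite{Di}.

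\medskip

Section \ref{sec2} contains two lemmas on partitions into boxes. Section \ref{sec3} constructs the sets of words. Section \ref{sec4} combines two such sets into a spectral pair and proves the results above. Throughout, $[m]=\{0,\dots,m-1\}$.

\section{Partitions into boxes}\label{sec2}

Let $\Omega=\Omega_1\times\dots\times\Omega_K$ be a product of finite sets. A \emph{box} is a product of arbitrary nonempty subsets, its \emph{sides}. A side is divisible by $a$ if its cardinality is. A \emph{$u$-line} is obtained by fixing all coordinates but the $u$-th. The following lemmas are in the spirit of the brick packing theorem of Katona and Sz\'asz \cite{KS}. It will matter that the lower bound on $|\Omega_v|$ depends only logarithmically on the moduli in the other directions. Fix an integer $L\ge1$ and put $\theta=(20L)^{-K}$.

\begin{lemma}\label{onedir}
Let $1\le u\le K$ and $e\in\ZZ$. Let $a,n_1,\dots,n_K$ be positive integers with $n_v\le2^L$ and $\gcd(a,n_1\cdots n_K)=1$. Suppose that $\theta|\Omega_v|\ge n_v$ for all $v$, and $\theta|\Omega_u|\ge an_u$. Then $\Omega$ can be partitioned into red and blue boxes, with $v$-th sides of size at least $\theta|\Omega_v|$, so that
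\begin{itemize}
\item the $v$-th side of each red box is divisible by $n_v$, for all $v$;
\item each $u$-line meets exactly one blue box, and its number of red points is $e$ modulo $a$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $v\ne u$. Choose disjoint sets $U_i,U_i',W_i\subset\Omega_v$ $(0\le i\le L)$ whose sizes lie between $|\Omega_v|/(20L)$ and $|\Omega_v|/(10L)$ and are congruent to $2^i,2^i,-2^i$ modulo $n_v$. Call these sets, and the rest of $\Omega_v$, the \emph{parts}. Let $U(b)$ be the union of the $U_i$ for which $2^i$ occurs in the binary expansion of $b$. The at most $7L$ sets
$$U_i\cup W_i,\quad U_i'\cup W_i,\quad U_i\cup U_i'\cup W_{i+1},\quad U(n_v),\quad \Omega_v\setminus U(|\Omega_v|\bmod n_v)$$
have sizes divisible by $n_v$. Work with $\ZZ_a$-valued functions modulo the span of their indicators. Then $\mathbf 1_{U_i}=2^i\mathbf 1_{U_0}$ and $n_v\mathbf 1_{U_0}=0$, so all $\mathbf 1_{U_i}$ vanish, and so does $\mathbf 1_{\Omega_v}$.

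Multiplying over $v\ne u$, we get $1\equiv\sum_l\lambda_l\mathbf 1_{Q_l}\pmod a$ on $\prod_{v\ne u}\Omega_v$. Here there are at most $(7L)^{K-1}$ boxes $Q_l$, with sides from the lists above. Choose disjoint $D_l\subset\Omega_u$ of sizes between $\theta|\Omega_u|$ and $2\theta|\Omega_u|$, with $n_u\mid|D_l|$ and $|D_l|\equiv e\lambda_l\pmod a$. They cover at most half of $\Omega_u$. The red boxes are the $Q_l\times D_l$. The blue boxes are the sets $Q\times(\Omega_u\setminus\bigcup_{Q_l\supset Q}D_l)$, where $Q$ is a product of parts.
\end{proof}

\begin{lemma}\label{twotypes}
Let $a_v,b_v$ be positive integers with $b_v\le2^L$, $\gcd(\prod a_v,\prod b_v)=1$ and $\theta^K|\Omega_v|\ge a_vb_v$. Then $\Omega$ can be partitioned into red and blue boxes, with $v$-th sides of size at least $\theta^K|\Omega_v|$, so that for all $v$ the $v$-th side is divisible by $b_v$ in red boxes and by $a_v$ in blue boxes.
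\end{lemma}

\begin{proof}
Apply Lemma \ref{onedir} with $u=1$, $a=a_1$, $n_v=b_v$ and $e=|\Omega_1|$. The first side of each blue box is divisible by $a_1$. Divide it into bundles of size $a_1$ and treat the bundles as points from now on. Repeat inside the blue boxes for $u=2,\dots,K$.
\end{proof}

\section{Words separated in several ways}\label{sec3}

Let $0<\delta\le1/100$. The number $B$ will be sufficiently large in terms of all other fixed parameters. A \emph{site} $r$ carries two integers $p_r,q_r\in[B,2B]$, with the ratio of the smaller to the larger in $[1-2\delta,1-\delta]$. The site is of \emph{kind I} if $q_r<p_r$, and of \emph{kind II} otherwise. All integers carried by all sites are assumed pairwise coprime. At a site $r$ we use four digits,
$$y_r,y_r'\in[p_r],\qquad t_r,z_r\in[q_r].$$

\begin{definition}
Two strings of digits are \emph{$\alpha$-separated at $r$} if
$$y_r\ne\tilde y_r,\qquad\text{or}\qquad t_r=\tilde t_r\ \text{ and }\ z_r\ne\tilde z_r.$$
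They are \emph{$\beta$-separated at $r$} if
$$t_r\ne\tilde t_r,\qquad\text{or}\qquad y_r=\tilde y_r\ \text{ and }\ y_r'\ne\tilde y_r'.$$
\end{definition}

Consider a set of sites, and put $Y=\prod[p_r]$, $T=\prod[q_r]$. An \emph{$\alpha$-word} with \emph{gap} $R$ has digits $y_r,t_r,z_r$ at the sites $r\notin R$. A \emph{$\beta$-word} has digits $y_r,t_r,y_r'$ there. Leaving the coordinates in $R$ free, the $y$-digits describe a subset of $Y$, the \emph{row} of the word. The $t$-digits likewise describe a subset of $T$, its \emph{column}. The pair (row, column) is its \emph{piece}. A piece $\pi$ with gap $R$ has
$$Q(\pi)=\prod_{r\notin R}q_r\ \ \alpha\text{-words}\qquad\text{and}\qquad P(\pi)=\prod_{r\notin R}p_r\ \ \beta\text{-words}.$$

An \emph{$\alpha$-code} is a set of $\alpha$-words, any two of which are $\alpha$-separated at a site outside both gaps. We define $\beta$-codes in the same way. Disjoint rows imply $\alpha$-separation, and disjoint columns imply $\beta$-separation. The \emph{profile} of a list of codes assigns to each piece the total number of words with that piece.

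\subsection{One packet}

A \emph{packet} consists of seven sites of the same kind. Put $P=|Y|$ and $Q=|T|$, and let $\eta>0$ be sufficiently small in terms of $\delta$.

\begin{definition}
A \emph{marking} of a packet is a family of disjoint sets $C_r\subset Y$, one for each site, such that $C_r$ is a union of $r$-lines, the number $n_r$ of $r$-lines outside $C_r$ is divisible by $p_rq_r$, and $\bigcup C_r$ has density at most $\eta$ in every hyperplane $y_s=c$.
\end{definition}

In a marked packet we use only the following rows: the $r$-lines in $C_r$, with gap $\{r\}$, and the unmarked points, with empty gap. For several marked packets we use products of these rows. A \emph{plan} is an $\alpha$-code with exactly one word for each row and each choice of the $z$-digits outside its gap.

We single out some \emph{default pieces}.
\begin{itemize}
\item In kind I, fix an injection $\psi$ from $T$ to the unmarked points that misses an unmarked point in every hyperplane. The default pieces are $(\psi(t),t)$, $t\in T$.
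\item In kind II we have $[p_r]\subset[q_r]$. Each row has one default piece, given by $t_r=y_r$ outside the gap.
\end{itemize}
Distinct default pieces have disjoint rows and disjoint columns. Hence all their $\alpha$-words form the \emph{default $\alpha$-code}, and all their $\beta$-words form the \emph{default $\beta$-code}.

\begin{lemma}\label{packet}
There is an absolute constant $C$ such that, for each marked packet and each integer $m\ge B^C$, one can choose plans $\cP_1,\dots,\cP_m$ and $\beta$-codes $\cQ_1,\dots,\cQ_m$ with the following properties.
\begin{enumerate}
\item[(i)] The two lists have the same profile, and its nonzero values are at least $\delta^2m/4$.
\item[(ii)] In kind I, every $\cP_i$ contains the default $\alpha$-code, and $\cQ_i$ is the default $\beta$-code for $i\le(1-15\delta)m$.
\item[(iii)] In kind II, every $\cQ_i$ consists of the default $\beta$-code and of words whose columns miss all default columns, and $\cP_i$ is the default $\alpha$-code for $i\le(1-15\delta)m$.
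\item[(iv)] On a row that is a line, $\cP_i$ depends only on $i$, $m$ and the line, and not otherwise on the marking.
\end{enumerate}
\end{lemma}

\begin{proof}
For a row, column or piece with gap $\{r\}$ write $p^*=p_r$, $q^*=q_r$. For the empty gap put $p^*=q^*=1$. All exponents $O(1)$ below are absolute.

\medskip\noindent\emph{Free pieces.}
In kind I, call the non-default rows and all points of $T$ \emph{free}. In kind II, all rows are free, as are the points of $T$ outside the default columns. For each site $v$ choose disjoint sets $E_v^{rs}\subset[q_v]$ of size $\lfloor\delta B/42\rfloor$, indexed by ordered pairs of distinct sites. Choose them independently of the marking, and outside $[p_v]$ in kind II. The sets
$$X_{rs}=\{t\in T: t_v\in E_v^{rs}\text{ for all }v\ne r,s\}$$
are disjoint and consist of free points. Call the $r$-lines in $X_{rs}$ \emph{spare}. A \emph{free piece} pairs a free one-point row with a free point, or an $r$-line of $C_r$ with a spare $r$-line. Every value of $y_s$ occurs in a free one-point row. Every value of $t_s$ occurs at a free point, and on a spare $r$-line for each $r\ne s$.

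\medskip\noindent\emph{A real solution.}
We define a weight $\nu\ge\delta^2/2$ on the default and free pieces such that each row has total weight $Q/q^*$ and each $t\in T$ has load $P$. The \emph{load} of $t$ is the sum of $p^*\nu$ over the pieces whose column contains $t$.

Give the default pieces weight $Q$ in kind I and $P/p^*$ in kind II. Each free row still needs weight at least $\delta Q/q^*$. For an $r$-line, spread this evenly over the spare $r$-lines. These form a proportion of all $r$-lines that is bounded below in terms of $\delta$. So for small $\eta$ this step adds at most $\delta P/2$ to any load.

Each free point now lacks a load between $\delta P/2$ and $P$. The total lacking load equals the total weight lacking from the one-point rows, since the row conditions and the load conditions both prescribe $\sum p^*q^*\nu=PQ$. Distribute the lacking weight of each row in proportion to the lacking loads. This defines $\nu$.

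\medskip\noindent\emph{Rounding.}
A \emph{constant item} consists of all $\alpha$-words, or all $\beta$-words, of one piece. Given two pieces with the same row and the same $t_s$, a \emph{split $\alpha$-item} consists of the $\alpha$-words of the first with $z_s=0$ and those of the second with $z_s\ne0$. Given two pieces with the same column and the same $y_s$, a \emph{split $\beta$-item} is formed likewise using $y_s'$. All items are codes.

We choose $m$ $\alpha$-items in every row, and $\beta$-items whose columns cover every point of $T$ exactly $m$ times. Both profiles will equal $m\nu$ on the default pieces, and will be within $B^{O(1)}$ of $m\nu$ on the free pieces.

In kind II, take $m$ constant $\beta$-items on each default piece. In a given row, a split item with the default piece first and a free piece second has $Q/(q^*q_s)$ default words. Using fewer than $q_s$ such items for each $s$, we obtain any prescribed number of default words modulo $Q/q^*$. Constant default items then make this number exactly $m\nu$. There are at least $(1-15\delta)m$ of them, as $(1-2\delta)^7\ge1-14\delta$. In kind I do the same with $\alpha$ and $\beta$ exchanged.

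All remaining items are constant items on free pieces, in numbers obtained by rounding. On a row that is a line, all choices of $\alpha$-items can be made without reference to the marking.

\medskip\noindent\emph{Correction.}
Let $\Delta$ be the difference of the two profiles. It has entries $B^{O(1)}$ and lies in the lattice $\cL_0$ of integer combinations of free pieces with $\sum p^*q^*\Delta=0$. We remove it by the following moves, in which $y,\tilde y$ are free one-point rows and $t,\tilde t$ are free points.
\begin{enumerate}
\item[(a)] Replace a constant $\alpha$-item in the row $y$ by another constant item or by a split item. This changes the profile by $(y,\tilde t)-(y,t)$ times $Q$, or times $Q/q_s$ if $t_s=\tilde t_s$.
\item[(b)] The same move for $\beta$-items gives $(\tilde y,t)-(y,t)$ times $P$, or times $P/p_s$ if $y_s=\tilde y_s$.
\item[(c)] For a free piece $(\rho,\kappa)$ with gap $\{r\}$, put $\partial=(\rho,\kappa)-p_r\sum_{t\in\kappa}(y,t)$. Exchanging its constant $\beta$-item with those of the pieces $(y,t)$, $t\in\kappa$, gives $\pm(P/p_r)\partial$. If $\rho$ and $y$ agree at a site $s\ne r$, we may exchange only the words with $y_s'=0$. This produces a $\beta$-code, which we regard as an item covering $\kappa$, and gives $\pm(P/(p_rp_s))\partial$.
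\end{enumerate}
Let $\cL\subset\cL_0$ be the lattice generated by these changes. The differences in (a) and (b), together with the vectors $\partial$, generate $\cL_0$. Hence $PQ\cL_0\subset\cL$. By the Chinese remainder theorem, $\Delta\in\cL$ will follow if $\Delta$ vanishes modulo $\cL$ and $p_s$, and also modulo $\cL$ and $q_s$, for every $s$.

Modulo $\cL$ and $p_s$, moves (a) and (b) identify all free pieces $(y,t)$ with $y_s=c$. Call their class $e_c$. By (c), a free piece with gap $\{s\}$ is $0$, and any other is $p^*q^*e_{y_s}$. Use the same formula for default pieces; this is harmless, as they cancel in $\Delta$. Each constant or split $\beta$-item then has value $0$. The $\alpha$-items have total value $mQn_s\sum_ce_c$, which is $0$ since $p_s\mid n_s$.

Modulo $\cL$ and $q_s$, all free pieces $(y,t)$ with $t_s=c$ have one class $e_c$. A free piece with column $\kappa$ is $p^*\sum_{t\in\kappa}e_{t_s}$, and we again extend the formula to default pieces. The $\beta$-items have total value $mP(Q/q_s)\sum_ce_c$. An $\alpha$-item has value $p_s(Q/q_s)\sum_ce_c$ if its gap is $\{s\}$, and $0$ otherwise. There are $P/p_s-n_s$ rows with gap $\{s\}$, and $q_s\mid n_s$, so the two totals agree.

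Thus $\Delta\in\cL$. Reducing the coefficients of the moves modulo $PQ$ leaves an element of $PQ\cL_0$ with entries $B^{O(1)}$. So $B^{O(1)}$ moves suffice. If $C$ is large enough, there are enough constant items to perform them all, and (i) holds afterwards. No move changes an $\alpha$-item on a line.

\medskip\noindent\emph{Assembly.}
Number the $\alpha$-items in each row from $1$ to $m$, with the constant default items first, and let $\cP_i$ be the union of those numbered $i$. The lines that support $\beta$-items are pairwise disjoint. So we can number the $\beta$-items in such a way that each number covers each point once, again with the constant default items first. This defines the $\cQ_i$ and gives (ii)--(iv).
\end{proof}

We fix one such choice for every marking and every $m$.

\subsection{One stack}

Let $h>C$ be an even integer, and set $\delta=1/(100h)$ and $k=7h$. A \emph{stack} consists of $h/2$ packets of kind I and $h/2$ packets of kind II. Its sites are numbered $1,\dots,k$.

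\begin{proposition}\label{stack}
Let the packets of a stack be marked. To every row $\rho$, with gap $R$, and every $z\in\prod_{r\notin R}[q_r]$, one can assign digits $t_r,y_r'$ $(r\notin R)$ so that:
\begin{enumerate}
\item[(i)] any two of the resulting strings are $\alpha$-separated at some site outside both gaps, and $\beta$-separated at some site outside both gaps;
\item[(ii)] each piece that occurs does so at least $cB^{3h}$ times, where $c=c(h)>0$;
\item[(iii)] the digits $t_r$ depend only on $\rho$, on $z$, and on the markings of the packets that do not meet $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to find one plan and one $\beta$-code with the same profile, satisfying (ii) and (iii), and then to match their words piece by piece.

First consider the half of the stack formed by the packets of one kind, and let $m\ge B^{3h}$. Apply Lemma \ref{packet} to its first packet. If a piece has multiplicity $m'$ in the resulting profile, apply the lemma to the second packet with $m'$ in place of $m$. Extend the $i$-th $\alpha$-word of this piece by all words of the $i$-th new plan, and its $i$-th $\beta$-word by all words of the $i$-th new $\beta$-code. Here words are ordered by the number of their code, and then lexicographically. Continue through the half.

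This gives $m$ plans and $m$ $\beta$-codes with a common profile, whose nonzero values are at least $(\delta^2/4)^{h/2}m$. Denote it by $G_{\rm I}(m)$ or $G_{\rm II}(m)$. Call a product of default pieces default. Then parts (ii) and (iii) of Lemma \ref{packet} hold for the half, with $m/2$ in place of $(1-15\delta)m$.

Let $\pi$ and $\tau$ range over the default pieces of the halves of kind I and II respectively. Both $Q(\pi)/P(\pi)$ and $P(\tau)/Q(\tau)$ lie in $[0.9,1]$. We form two families of words.

For each $\tau$, take the lists with profile $G_{\rm I}(Q(\tau))$. Delete the first $Q(\tau)-P(\tau)$ $\beta$-codes, which are default, and remove the default words from every plan. Extend the $Q(\tau)$ $\alpha$-words and the $P(\tau)$ $\beta$-words of $\tau$ by the remaining codes, one code for each word.

For each $\pi$, take the lists with profile $G_{\rm II}(P(\pi))$. Delete the first $P(\pi)-Q(\pi)$ plans, which are default, and remove the default words from every $\beta$-code. Extend the words of $\pi$ by the remaining codes in the same way.

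Within each family the words are separated. The $\alpha$-words of the first family fill the rows whose kind I part is not default, and those of the second fill the other rows. So together they form a plan. The kind II column of a $\beta$-word is default in the first family, and misses all default columns in the second. So the $\beta$-words form a code. Both profiles equal
$$\sum_\tau G_{\rm I}(Q(\tau))\otimes\tau+\sum_\pi\pi\otimes G_{\rm II}(P(\pi))-\sum_{\pi,\tau}P(\pi)Q(\tau)\,\pi\otimes\tau .$$
The value at $\pi\otimes\tau$ is $Q(\pi)Q(\tau)+P(\pi)P(\tau)-P(\pi)Q(\tau)\ge0.8P(\pi)Q(\tau)$. Since $P(\pi),Q(\tau)\ge B^{3h}$, we obtain (ii).

Along a fixed row, each multiplicity and each ordering used above is determined by the $\alpha$-words already constructed in that row. A line of kind I is never a default row, and the default piece of a line of kind II depends only on the line. So (iii) follows from Lemma \ref{packet}(iv).
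\end{proof}

\subsection{Several stacks}

An \emph{array} consists of $K$ stacks, each divided into packets in the same way. Its sites are $(u,r)$, where $1\le u\le K$ and $1\le r\le k$. We write $y^u_r$, and so on, for the digits, and put $m_{u,r}=p_{u,r}q_{u,r}$.

\begin{lemma}\label{marks}
Fix a packet position $\Gamma\subset\{1,\dots,k\}$ and let $Y^u=\prod_{s\in\Gamma}[p_{u,s}]$. There are disjoint sets $C_r\subset\prod_uY^u$ $(r\in\Gamma)$ such that membership in $C_r$ does not depend on $y_r^1,\dots,y_r^K$, and fixing the digits in all stacks but one always induces a marking in the remaining stack.
\end{lemma}

\begin{proof}
Take $J\ge7K$ with $7K(2/J)^5\le\eta$. Split each $[p_{v,s}]$ into $J$ nearly equal parts indexed by $\ZZ_J$. Let $\gamma_s\in\ZZ_J$ be the sum over $v$ of the indices of the parts containing $y^v_s$. Choose distinct $\iota(r,u)\in\ZZ_J$. The regions
$$Z_{r,u}=\{\gamma_s=\iota(r,u)\text{ for all }s\in\Gamma\setminus\{r\}\}$$
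are disjoint, and their union satisfies the density condition.

Omit the digits $y_r^v$. Then $Z_{r,u}$ is a union of boxes in $\prod_v\bigl(\prod_{s\ne r}[p_{v,s}]\bigr)$ with sides of size at least $(B/(2J))^6$, and every line meets exactly one of these boxes. In each of them apply Lemma \ref{onedir} with $L=O(\log B)$ and
$$a=m_{u,r},\qquad e=|Y^u|/p_{u,r},\qquad n_u=1,\qquad n_v=m_{v,r}\quad(v\ne u).$$
Let $C_r$ consist of all red points obtained for $u=1,\dots,K$, with the omitted digits free. On a $u$-line, $Z_{r,u}$ contributes $|Y^u|/p_{u,r}$ red points modulo $m_{u,r}$, and the other regions contribute $0$. This is the required divisibility.
\end{proof}

Fix such sets for every packet position. An \emph{atom} $\sigma=(y,z)$ is a choice of the digits $y,z$ at all sites of the array. Let $R$ be the set of $r$ for which $y$ lies in $C_r$, so that $|R|\le h$. The \emph{label} of $\sigma$ in stack $u$ is $(z^u_r)_{r\notin R}$.

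Proposition \ref{stack}, applied to the markings induced in stack $u$, assigns digits $t^u_r$ $(r\notin R)$ to this label. By part (iii), the assignment is unchanged if we vary any of the digits $y^v_r$ with $r\in R$. Fix $R$ and the digits $y^u_r,t^u_r$ for all $u$ and all $r\notin R$. The tuples of labels that produce these digits form a product $\Omega_1\times\dots\times\Omega_K$, which we call a \emph{cell} if it is nonempty. By part (ii),
\begin{equation}\label{big}
|\Omega_u|\ge cB^{3h}.
\end{equation}

Suppose that each cell is partitioned into boxes, that each box has an \emph{index} $j\in R\cup\{0\}$, and that its $u$-th side is divisible by $\prod_{r\in R\setminus\{j\}}m_{u,r}$ for all $u$. Identify that side with
\begin{equation}\label{coords}
\prod_{r\in R\setminus\{j\}}\bigl([p_{u,r}]\times[q_{u,r}]\bigr)\times\Omega_u'.
\end{equation}
We now complete the digits of an atom in stack $u$. If its label has coordinates $(c_r,d_r)$ in \eqref{coords}, put $y'^u_r=c_r$ and $t^u_r=d_r$ for $r\in R\setminus\{j\}$. If $j\ne0$, put $y'^u_j=t^u_j=0$. The \emph{exchanged label} is obtained from the label by replacing each $(c_r,d_r)$ with $(y^u_r,z^u_r)$. For $r\notin R$, let $y'^u_r$ be the digit that Proposition \ref{stack} assigns to the exchanged label.

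Note that changing the $\Omega_u'$-coordinate of a label changes no digit $y$ or $t$. Among the $z$-digits it changes only $z^u_r$ with $r\notin R$.

\begin{proposition}\label{array}
Any two distinct atoms are $\alpha$-separated at some site. If their boxes have indices $j,\tilde j$, then for every $u$ one of the following holds:
\begin{enumerate}
\item[(a)] they are $\alpha$-separated at a site outside stack $u$;
\item[(b)] they are $\beta$-separated at a site $(u,r)$ with $r\notin\{j,\tilde j\}$;
\item[(c)] they have the same box and the same labels, $j\ne0$, and they are $\alpha$-separated at $(u,j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the first claim we may assume that the $y$-digits agree. If a label differs, use Proposition \ref{stack}(i). Otherwise all $t$-digits agree, and some $z$-digit differs.

Now suppose that (a) and (b) fail. The $y$-digits outside stack $u$ agree, so the same markings are used in stack $u$. By Proposition \ref{stack}(i), the atoms have the same row and the same exchanged label there. Hence $R$ is the same, and the $y$-digits differ at most at sites $(u,r)$ with $r\in R$. In every other stack the $t$-digits outside $R$ are therefore assigned by the same rule, so the labels agree.

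A label and its exchanged label lie in the same side of the same box. So the two atoms have the same cell and the same box. Outside stack $u$ their $t$-digits now agree, and hence so do their $z$-digits. For $r\in R\setminus\{j\}$, equality of the exchanged labels shows that the pairs $(y^u_r,z^u_r)$ agree. Since (b) fails, the pairs $(c_r,d_r)$ agree too. Thus the labels in stack $u$ agree, and the atoms can differ only in $(y^u_j,z^u_j)$ with $j\ne0$. As $t^u_j=0$ for both, (c) holds.
\end{proof}

\section{Spectral sets violating the (T1) and (T2) conditions}\label{sec4}

Fix $M$ and $f$. Take an even $h>\max(C,4M)$, and put $k=7h$ and $K=k+2M$. We use two arrays, one for the set $A$ and one for its spectrum $\Lambda$, and speak of the \emph{$A$-side} and the \emph{$\Lambda$-side}.

The $4Kk$ integers at their sites are chosen pairwise coprime and coprime to $M$. For large $B$ they can be primes, by the prime number theorem. Alternatively, given $k_0(M)=8Kk$ primes, reserve two of them for each integer. Products of powers of two distinct primes meet every interval $[x,(1+\delta/10)x]$ with $x$ large, so the size conditions can again be met.

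Let $n_A$ and $n_\Lambda$ be the products of these integers over the two arrays, and put $n=n_An_\Lambda$. Let $G_A$ and $G_\Lambda$ be the products of the groups $\ZZ_{p^2}\times\ZZ_{q^2}$ over the respective sites. Then
$$G=G_A\times G_\Lambda\times\ZZ_{M^3}\cong\ZZ_{M^3n^2}.$$
We identify $G$ with its dual through the symmetric pairing $\langle\cdot,\cdot\rangle$ given by $e^{2\pi iab/d}$ on each factor $\ZZ_d$.

At a site, encode the four digits as $(y+py',\,t+qz)\in\ZZ_{p^2}\times\ZZ_{q^2}$, and put
$$U=p[p]\times[q],\qquad V=[p]\times q[q].$$
Fix a bijection between $U$ and $V$. If $d$ is the difference of two encoded strings, summing geometric series gives
\begin{equation}\label{vanish}
\sum_{w\in U}\langle w,d\rangle=0\ \text{ under $\alpha$-separation},\qquad
\sum_{w\in V}\langle w,d\rangle=0\ \text{ under $\beta$-separation}.
\end{equation}

\subsection{Classes of atoms}

Each atom will have a \emph{class} in $\{0,\dots,K\}$. A class $j\ge1$ refers to stack $j$ of the other array. Classes above $k$ are \emph{special}. They are governed by the following subsets of $[M^2]$:
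$$E=M[M],\qquad S=E\cup\{1,\dots,M-1\},\qquad N_c=\{cM,1,\dots,M-1\}\quad(c\in[M]).$$
Let $\cN=\{N_0,\dots,N_{M-1},E,\emptyset\}$. Use $2M-1$ special classes $i$ on the $\Lambda$-side, one for each element $s(i)\in S$. Use $M+2$ special classes $j$ on the $A$-side, one for each set $N(j)\in\cN$.

For a large integer $H$, define positive functions on $[M]$ by
$$\mu_{N_c}=H+f,\qquad \mu_E=H+(M-1)f,\qquad \mu_\emptyset=H-(M-1)f.$$
Then
\begin{equation}\label{mu}
\sum_{N\not\ni s}\mu_N\ \text{ is constant for every }s\in S,\qquad\text{while}\qquad\sum_{N\in\cN}\mu_N=(M+2)H+Mf.
\end{equation}
On the $A$-side, let $\cJ$ be a list containing each pair $(j,x)$, with $j$ special and $x\in[M]$, exactly $\mu_{N(j)}(x)$ times. On the $\Lambda$-side, let $\cJ$ be the list of the $2M-1$ pairs $(i,s(i))$.

\medskip

On either side, for $u\le k$ and $j\ge1$, let $b_{u,j}$ be the product $pq$ at the site $(j,u)$ of the \emph{other} array. Put $b_{u,j}=1$ if $u>k$ or $j=0$. We partition each cell into boxes of two sorts:
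\begin{itemize}
\item \emph{special} boxes, of index $0$, whose $u$-th side is divisible by $|\cJ|\prod_{j>k}b_{u,j}\prod_{r\in R}m_{u,r}$;
\item \emph{plain} boxes, of some index $j\in R\cup\{0\}$, whose $u$-th side is divisible by $b_{u,j}\prod_{r\in R\setminus\{j\}}m_{u,r}$, and on the $\Lambda$-side by $M$ as well.
\end{itemize}

On the $A$-side, first cut each $\Omega_u$ into two parts of comparable size so that one of the resulting $2^K$ boxes is special. On the $\Lambda$-side, first apply Lemma \ref{twotypes} with $a_u=M$, declare the red boxes special, and bundle the sides of the blue boxes into sets of size $M$. This is possible because $\gcd(M,2M-1)=1$.

On both sides, now treat the elements $r\in R$ in increasing order. In each remaining box apply Lemma \ref{twotypes} with
$$a_u=m_{u,r},\qquad b_u=b_{u,r}\prod_{r'\in R,\ r'>r}m_{u,r'}.$$
The red boxes are plain of index $r$. In the blue boxes, bundle the $u$-th side into sets of size $m_{u,r}$ and continue. The boxes left at the end are plain of index $0$. At every step the product of the bundle size and the moduli in one direction is $O(B^{2h+4M})$, and the sides lose only powers of $\log B$. So \eqref{big} and $h>4M$ justify each step.

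\medskip

These partitions define all digits of all atoms, as in Section \ref{sec3}. The extra divisibility lets us introduce the following independent coordinates on the sets $\Omega_u'$ of \eqref{coords}.

For each special class $u$ of the other side there is a coordinate $g_u$. It ranges over $\ZZ_{|\cJ|}$ in special boxes, and over $[M]$ in plain boxes of the $\Lambda$-side. In a special box, the entry of $\cJ$ numbered $\sum_ug_u$ gives the class of an atom $\sigma$ and a number $x(\sigma)$. In a plain box the class is the index. In plain boxes of the $\Lambda$-side we also put
$$x(\sigma)=\Bigl(\sum_{N(u)\ne E}g_u\bmod M\Bigr)+Mg_{u_E},\qquad\text{where }N(u_E)=E.$$

For each $u\le k$ and each class $j\ge1$ occurring in the box, there is a coordinate on $\Omega'_u$ ranging over the set $U$ of the site $(j,u)$ of the other array. For an atom $\sigma$ of class $j$, denote its value by $\xi_u(\sigma)$. Changing $\xi_u$ changes neither the class nor $x(\sigma)$. For class $0$ put $\xi_u=0$.

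\medskip

For an $A$-class $j$ and a $\Lambda$-class $i$, exactly one side will be \emph{active}. The $\Lambda$-side is active if $j$ is special and either $i$ is not special or $s(i)\in N(j)$. Otherwise the $A$-side is active.

Fix a side and a special class $u$ of the other side. Consider the atoms whose class, together with $u$, makes their own side active. On the $A$-side keep only those of special class. We divide these atoms into ordered $M$-tuples $(\sigma_0,\dots,\sigma_{M-1})$, called \emph{$u$-teams}. The members of a team differ only in $g_u$, and their values $x(\sigma_l)$ are
\begin{equation}\label{team}
\begin{cases}\text{congruent modulo $M$ and distinct modulo $M^2$}&\text{on the $\Lambda$-side if }N(u)=E,\\ \text{distinct modulo }M&\text{in all other cases.}\end{cases}
\end{equation}
In a plain box of the $\Lambda$-side, a team is obtained by letting $g_u$ vary. In a special box, varying $g_u$ runs through $\cJ$ once. On the $\Lambda$-side the atoms considered then have $x(\sigma)\in N(u)$, and they form one team or none. On the $A$-side their values $x(\sigma)$ are equidistributed by \eqref{mu}, so they can be divided into teams.

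\subsection{The spectral pair}

The following definitions apply to both sides. For a class $j$, let $W_j$ be the product over the sites of the other array of $V$ in stack $j$ and $U$ in all other stacks. A \emph{point} of class $j$ is a triple
$$(\sigma,w,\omega),\qquad\sigma\text{ an atom of class }j,\quad w\in W_j,\quad\omega\in[M].$$
Each side has $Mn$ points. For $0\le u\le K$, the \emph{$u$-key} of the point is the following atom.
\begin{itemize}
\item If $1\le u\le k$ and $j\ne0$, it is $\sigma$ with $\xi_u$ replaced by the element of $U$ corresponding to $w_{(j,u)}\in V$.
\item If $\sigma$ belongs to a $u$-team $(\sigma_0,\dots,\sigma_{M-1})$, it is $\sigma_\omega$.
\item Otherwise it is $\sigma$.
\end{itemize}
The $u$-key differs from $\sigma$ at most in the $\Omega'_u$-coordinate.

We map points into $G$. In the group of its own array, a point is encoded by the digits $y,t,z$ of $\sigma$ and, in each stack $u$, the digits $y'$ of its $u$-key. In the group of the other array its coordinate is $w+\sum_u\xi_u(\sigma)$. Its coordinate in $\ZZ_{M^3}$ is
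$$\begin{cases}\omega&\text{on the $A$-side, if $j$ is not special},\\ x(\sigma)+M\omega&\text{on the $A$-side, if }N(j)=E,\\ x(\sigma)+M^2\omega&\text{in all other cases.}\end{cases}$$
Let $A$ and $\Lambda$ be the resulting families in $G$. The form of $U$ and $V$ gives two facts.
\begin{enumerate}
\item[(F1)] The digits $y'$ in stack $v$ do not affect the pairing with a point of the other side whose class is not $v$.
\item[(F2)] The digit $z^v_r$ enters the pairing with a point of class $v$ of the other side only through the coordinate $\xi_r$ of that point.
\end{enumerate}

\medskip

For each class $i$ of the other side, we partition the points of class $j$ into \emph{$i$-leaves}. If $1\le i\le k$ and $j\ne0$, a leaf is obtained by fixing $w_{(j,i)}$ and all of $\sigma$ except $\xi_i$, while $\xi_i$ and the other components of $w$ vary. Otherwise we fix $\sigma$ and let $w$ vary. In either case $\omega$ is fixed if this side is active for the two classes, and varies if it is not.

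The $i$-key is constant on an $i$-leaf. Two points with the same $i$-key can lie in different $i$-leaves in only two ways. Either their atoms are distinct members of an $i$-team, or they are $A$-points of non-special class with different $\omega$. In both cases their side is active for each of them.

\begin{lemma}\label{leaves}
Let $a,\tilde a$ be points of one side, of classes $j,\tilde j$. Let $F$ be a $j$-leaf of the other side, consisting of points of class $i$.
\begin{enumerate}
\item[(i)] If $a,\tilde a$ lie in the same $i$-leaf, then $\langle\lambda,a-\tilde a\rangle$ is constant for $\lambda\in F$.
\item[(ii)] Otherwise $\sum_{\lambda\in F}\langle\lambda,a-\tilde a\rangle=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We show that $\langle\lambda-\tilde\lambda,a-\tilde a\rangle=1$ for $\lambda,\tilde\lambda\in F$. In $\ZZ_{M^3}$, the coordinate of the active side is constant on its leaf. Next consider the array of $a$. The digits $y,t$ of $a$ and $\tilde a$ agree. Their digits $y'$ differ only outside stack $i$, and contribute nothing by (F1). Their digits $z$ differ only at sites $(i,r)$ with $r\ne j$. For such $r$ the coordinate $\xi_r$ is constant on $F$, so these contribute nothing by (F2). The other array is treated symmetrically.

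\smallskip
(ii) In each case we vary one free parameter of $F$, with the others fixed, and obtain a zero sum.

Suppose first that the $i$-keys of $a$ and $\tilde a$ differ. Apply Proposition \ref{array} to them with $u=i$. For $i=0$, use its first assertion as case (a). In each of the three cases, the digits that separate the keys are also digits of $a$ and $\tilde a$.

In case (a), vary the component of $w$ at the separating site. It runs over $U$ and nothing else in $\lambda$ changes, so \eqref{vanish} applies.

In case (b), the site is $(i,r)$ with $r\notin\{j,\tilde j\}$. Vary $w_{(i,r)}\in V$. Apart from the coordinate at this site, only the digits $y'$ of $\lambda$ in stack $r$ can change. They have no effect by (F1), and \eqref{vanish} applies.

In case (c), we have $i\ne0$ and $1\le j=\tilde j\le k$. Moreover $a$ and $\tilde a$ have the same $\xi_r$ for all $r\ne i$. Vary the coordinate $\xi_j$ of $\lambda$, which runs over the set $U$ at the site $(i,j)$. This has two further effects on $\lambda$. It can change digits $y'$ outside stack $j$, which is harmless by (F1). It can also change digits $z^j_r$ with $r\ne i$, which is harmless by (F2). Again \eqref{vanish} applies.

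Suppose finally that the $i$-keys agree. The side of $a$ is active for $i$ and $j$, and for $i$ and $\tilde j$. So $\omega$ is a free parameter of $F$, and the atom of $\lambda$ lies in no $j$-team and no $\tilde j$-team. Varying $\omega$ can therefore change the digits $y'$ of $\lambda$ only outside stacks $j$ and $\tilde j$, which is harmless by (F1). What remains is a multiple of
$$\sum_{\omega\in[M]}\exp(2\pi\sqrt{-1}\,\ell\omega d/M^3),$$
where $d$ is the $\ZZ_{M^3}$-coordinate of $a-\tilde a$. Here $\ell=M$ if $F$ is on the $A$-side and $N(i)=E$, and $\ell=M^2$ otherwise. If $\ell=M$, then \eqref{team} gives $M\mid d$ and $M^2\nmid d$. If $\ell=M^2$, then $M\nmid d$, either by \eqref{team} or because $a,\tilde a$ are non-special $A$-points with different $\omega$. In both cases the sum vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathbf H=(\langle\lambda,a\rangle)_{\lambda\in\Lambda,\,a\in A}$, a square matrix of order $Mn$. Call $F\times F'$ a \emph{rectangle} if, for some $i$ and $j$, the set $F\subset\Lambda$ is a $j$-leaf of class $i$ and $F'\subset A$ is an $i$-leaf of class $j$. The rectangles partition $\Lambda\times A$. Exactly one side is active, so $|F||F'|=Mn$. Hence there are $Mn$ rectangles.

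By Lemma \ref{leaves}(i), on a rectangle we have $\mathbf H(\lambda,a)=\phi(\lambda)\overline{\chi(a)}$ with $|\phi|=|\chi|=1$. Extend $\phi$ and $\chi$ by zero. Lemma \ref{leaves}(ii), applied to both sides, gives
$$\mathbf H^*\phi=|F|\chi,\qquad \mathbf H\chi=|F'|\phi,\qquad\text{and so}\qquad\mathbf H\mathbf H^*\phi=Mn\,\phi .$$
For two distinct rectangles, either $\phi,\tilde\phi$ or $\chi,\tilde\chi$ have disjoint supports. In the second case $Mn(\phi,\tilde\phi)=(\mathbf H^*\phi,\mathbf H^*\tilde\phi)=0$. So the $Mn$ vectors $\phi$ form an orthogonal basis, and $\mathbf H\mathbf H^*=Mn\,I$. In particular the points of $A$ are distinct elements of $G$, and $A$ is spectral.

Identify $G$ with $\ZZ_{M^3n^2}$ by the Chinese remainder theorem. The points of $A$ of non-special class are equidistributed modulo $M$. An atom $\sigma$ of special class contributes $Mn_\Lambda$ points congruent to $x(\sigma)$. Special boxes exist, and each uses all entries of $\cJ$ equally often. So \eqref{shadow} follows from the second part of \eqref{mu}.
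\end{proof}

\begin{proof}[Proof of Corollary \ref{patterns}]
Let $f$ be the coefficient sequence of $\prod_{d\in D}\Phi_d$, which has degree less than $M$. By \eqref{shadow},
$$A(X)\equiv c_0(1+X+\dots+X^{M-1})+c_1\prod_{d\in D}\Phi_d(X)\pmod{X^M-1}.$$
Evaluating at the $M$-th roots of unity gives the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{T1}]
Take $M=p$, a nonconstant $f$, and $n$ square-free. Recall that $\Phi_{p^\alpha}\mid A(X)$ exactly when, within each residue class modulo $p^{\alpha-1}$, the $\alpha$-th base $p$ digit is equidistributed on $A$.

For $\alpha=1$ this fails by \eqref{shadow}. For $\alpha=2,3$, the digit is either equidistributed or identically zero on the points of any one atom. It is zero for atoms of non-special class, and such atoms exist. So the digit is not equidistributed on $A$.

Finally, choose nonnegative integer representatives whose fourth digit is $0$, except for one element $a_0$ whose fourth digit is $1$. Any occupied class modulo $p^3$ that avoids $a_0$ excludes $\alpha=4$. Since $a_0$ is alone in its class modulo $p^4$, all $\alpha\ge5$ are excluded.

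Thus $A$ violates (T1) and does not tile $\ZZ$ \cite{CM}. Write the characters in $\Lambda$ as $x\mapsto e^{2\pi i\gamma x}$ with $\gamma\in\Gamma\subset[0,1)$. Then $\Gamma+\ZZ$ is a spectrum of $A+[0,1)$. A tiling of $\RR$ by this set would restrict, on almost every coset of $\ZZ$, to a tiling by translates of $A$. So there is no such tiling.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW} \"A. Baumeler, S. Wolf, \emph{The space of logically consistent classical processes without causal order}, arXiv:1507.01714.

\bibitem{CM} E. Coven, A. Meyerowitz, \emph{Tiling the integers with translates of one finite set}, J. Algebra 212 (1999), 161--174.

\bibitem{Cr} R. Craigen, \emph{The craft of weaving matrices}, Congr. Numer. 92 (1993), 9--28.

\bibitem{Di} P. Di\c{t}\u{a}, \emph{Some results on the parametrization of complex Hadamard matrices}, J. Phys. A 37 (2004), 5355--5374.

\bibitem{FK} S. Fan, G. Kiss, \emph{Positive-definite weak tilings in cyclic groups}, arXiv:2612.15147.

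\bibitem{Fu} B. Fuglede, \emph{Commuting self-adjoint partial differential operators and a group theoretic problem}, J. Funct. Anal. 16 (1974), 101--121.

\bibitem{KS} G. Katona, D. Sz\'asz, \emph{Matching problems}, J. Combin. Theory Ser. B 10 (1971), 60--92.

\bibitem{KLMS} G. Kiss, I. Londner, M. Matolcsi, G. Somlai, \emph{Functional tilings and the Coven--Meyerowitz tiling conditions}, Discrete Analysis 2025:18.

\bibitem{KMaMS} G. Kiss, C. Marshall, M. Matolcsi, G. Somlai, \emph{Nonnegative weak tilings and the Coven--Meyerowitz condition (T2)}, arXiv:2611.13593.

\bibitem{KMMS} G. Kiss, D. Matolcsi, M. Matolcsi, G. Somlai, \emph{Tiling and weak tiling in $(\ZZ_p)^d$}, Sampl. Theory Signal Process. Data Anal. 22 (2024).

\bibitem{La} I. {\L}aba, \emph{The spectral set conjecture and multiplicative properties of roots of polynomials}, J. London Math. Soc. 65 (2002), 661--671.

\bibitem{LRW} J. Lagarias, J. Reeds, Y. Wang, \emph{Orthonormal bases of exponentials for the $n$-cube}, Duke Math. J. 103 (2000), 25--37.

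\bibitem{Pr} J. Prajapati, \emph{Coven--Meyerowitz T2 necessity through coprime stripe collapse}, arXiv:2609.22280.

\bibitem{SW} Z.-J. Song, W.-J. Wang, \emph{Fuglede's conjecture holds on $\ZZ_{p^aq^b}$}, arXiv:2611.38476.

\bibitem{Sz} S. Szab\'o, \emph{A type of factorization of finite abelian groups}, Discrete Math. 54 (1985), 121--124.

\bibitem{TZ} H. Tan, Y. Zhang, \emph{Fuglede's conjecture for cyclic groups of square-free order}, arXiv:2610.02218.

\bibitem{Tao} T. Tao, \emph{Fuglede's conjecture is false in 5 and higher dimensions}, Math. Res. Lett. 11 (2004), 251--258.

\bibitem{Zh} T. Zhang, \emph{Both directions of Fuglede's conjecture fail in dimension two}, arXiv:2607.15632.

\end{thebibliography}

\end{document}
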